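\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\nconn}{\nleftrightarrow}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ann}{Ann}

\title{Transient groups and $\beta_c<\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The arboreal gas is Bernoulli bond percolation conditioned to contain no cycle.
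We prove that on a transitive graph it has a percolating phase if and only if the graph is transient.
Among infinite finitely generated groups, the exceptions are therefore the groups that are virtually $\Z$ or virtually $\Z^2$.
On these, and in particular on the square lattice, we show that tree sizes have exponential tails at every value of the parameter.
This is the mass gap predicted by Caracciolo, Jacobsen, Saleur, Sokal and Sportiello.
On $\Z^d$, and on every residually finite amenable group, we show that the density of infinite trees is continuous in the parameter.

The main new tool is the log-concavity of a random Schr\"odinger potential that encodes the model.
\end{abstract}

\maketitle

\section{Introduction}

Which groups are large enough to carry a phase transition?
For Bernoulli percolation, Benjamini and Schramm \cite{BS} conjectured that the answer is all those that are not virtually cyclic.
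Raoufi and Yadin \cite{RY} proved this for virtually indicable groups.
They also showed that these groups have transient clusters for $p$ near $1$, unless they are virtually $\Z$ or virtually $\Z^2$.
The Bernoulli theory has since been completed.
The conjecture was proved in \cite{DGRSY} and extended in \cite{EST,HST}.
Supercritical clusters of transient transitive graphs are transient \cite{DERST}, and the absence of critical infinite clusters is proved in the preprint \cite{OAI}.

In this paper we answer the same question for percolation conditioned to have no cycles.
The conditioned model is dominated by the Bernoulli one, so percolation for it is a stronger statement.
It has no FKG inequality, and it is not known to be monotone in its parameter or in the graph.
In particular, finding a good subgraph, as one does in \cite{RY}, is of no help.

\subsection{The arboreal gas on groups}

A {\bf network} is a finite multigraph with edge weights $\beta_e>0$.
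The {\bf arboreal gas} on a network is the random acyclic set of edges $F$ with law
$$ \Pr[F]=\frac1Z\prod_{e\in F}\beta_e . $$
It is bond percolation with parameters $\beta_e/(1+\beta_e)$, conditioned on being a forest.
Given all other edges, $e$ is open with probability $0$ or $\beta_e/(1+\beta_e)$, which gives the domination just mentioned.
We write $x\conn y$ if $x$ and $y$ are in the same component of $F$.

Let $\Gamma$ be an infinite connected locally finite simple graph, with a fixed vertex $o$ and balls $B(x,r)$.
For a finite vertex set $\Lambda$, let $\partial\Lambda$ be the set of its vertices that have a neighbor outside $\Lambda$.
A {\bf boundary condition} is a partition $\xi$ of $\partial\Lambda$, and it is {\bf wired} if it has one block.
Let $\Pr^\xi_{\Lambda,\beta}$ be the arboreal gas with constant weight $\beta$ on the graph induced on $\Lambda$, with each block of $\xi$ identified to a point.
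The {\bf tree} $T_x$ is the component of $x$ in $F$ regarded as a subgraph of $\Gamma$, that is, without the identifications.
A {\bf limit measure} is any weak limit of measures $\Pr^{\xi_n}_{\Lambda_n,\beta}$ with $\Lambda_n$ exhausting $\Gamma$. Set
$$ \beta_c(\Gamma)=\inf\{\beta \ : \ \Pr[\,|T_o|=\infty\,]>0 \text{ for some limit measure } \Pr \text{ at } \beta\}. $$

The model is understood on complete graphs \cite{LuP} and on wired regular trees \cite{Easo,RX}.
On $\Z^2$, Bauerschmidt, Crawford, Helmuth and Swan \cite{BCHS} proved that connection probabilities decay at least like a small power of the distance, and that translation invariant limits have no infinite trees (see also \cite{HH}).
The field theory of \cite{CJSSS} predicts exponential decay for every $\beta$.
This is the counterpart for forests of Polyakov's prediction for the Heisenberg model, on which see \cite{DHY}.
On $\Z^d$ with $d\ge3$, Bauerschmidt, Crawford and Helmuth \cite{BCH} proved percolation for large $\beta$ by a renormalization group analysis on tori.
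Their method also gives fine asymptotics of correlations, which ours does not.
To our knowledge, both the exponential decay on $\Z^2$ and the case of a general group have remained open.

Let $R(\Gamma)$ be the effective resistance from $o$ to infinity. Our main result is the following dichotomy.

\begin{thm}\label{thm:main}
Let $\Gamma$ be transitive.
\begin{enumerate}
\item If $\Gamma$ is transient and $\beta\ge10^6R(\Gamma)$, then every limit of wired measures satisfies
$$\Pr[\,|T_o|=\infty\,]\ge1-6R(\Gamma)/\beta.$$
\item If $\Gamma$ is recurrent, then for every $\beta>0$ there is $c>0$ such that every limit measure satisfies
$$\Pr[\,|T_o|>n\,]\le e^{-cn}\qquad\text{for all } n\ge1 .$$
\end{enumerate}
\end{thm}

Varopoulos' classification of recurrent groups \cite[Theorem 3.24]{Woess} turns this into an algebraic statement.

\begin{cor}
A Cayley graph of an infinite finitely generated group $G$ has $\beta_c<\infty$ if and only if $G$ is neither virtually $\Z$ nor virtually $\Z^2$.
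\end{cor}

Tessera and Tointon \cite{TT} proved that a transient transitive graph of degree $\Delta$ has $R(\Gamma)\le C/\Delta$, with $C$ universal.
So $1/\Delta\le\beta_c\le C'/\Delta$ for all such graphs, the lower bound coming from domination.

\subsection{The critical point}

Simulations indicate that the transition on $\Z^d$, $d\geq 3$, is continuous \cite{DGS}. We prove this, using the order parameter of \cite{BCH}.

Let $\Gamma_n$ be finite connected transitive graphs converging locally to $\Gamma$.
Give their edges weight $\beta$, and add a {\bf ghost} vertex $\rho$, joined to every other vertex by an edge of weight $h>0$.
Let $M_n(\beta,h)=\Pr[o\conn\rho]$. As before, $T_x$ is the component of $x$ in $F\cap\Gamma_n$.

\begin{thm}\label{thm:cont}
Suppose that $\Gamma$ is an amenable transitive graph and that $\Gamma_n\to\Gamma$ as above. Then
$$ \theta(\beta):=\lim_{h\downarrow0}\limsup_{n\to\infty}M_n(\beta,h)=\lim_{h\downarrow0}\liminf_{n\to\infty}M_n(\beta,h) $$
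is a continuous function of $\beta\in(0,\infty)$.
Every subsequential local limit of $F\cap\Gamma_n$, as $n\to\infty$ and then $h\downarrow0$, satisfies $\Pr[\,|T_o|=\infty\,]=\theta(\beta)$.
\end{thm}

The theorem applies to every Cayley graph of a residually finite amenable group.
Examples are $\Z^d$, nilpotent groups, the lamplighter group and the Grigorchuk group.
When $\Gamma$ is transient, $\inf\{\beta:\theta(\beta)>0\}$ is positive by domination and finite by Theorem \ref{thm:network} below.
At this critical value all trees of these limits are therefore finite.
We do not prove that $\theta$ is monotone, so we do not know that $\{\theta>0\}$ is a single interval.

\subsection{A reduction}

Theorem \ref{thm:main} reduces to two statements that involve no symmetry.
In a network, $R(x,y)$ denotes the effective resistance when the weights are read as conductances.

\begin{thm}\label{thm:network}
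Let $\rho$ be a vertex of a connected network, and suppose that $R(x,\rho)\le10^{-6}$ for all $x$. Then for all $x$,
$$ \frac{R(x,\rho)}{1+R(x,\rho)}\le\Pr[x\nconn\rho]\le6R(x,\rho). $$
\end{thm}

For example, at large $\beta$ this gives a giant tree on bounded degree expanders, and on boxes of $\Z^d$, $d\ge3$, with free boundary conditions.

\begin{thm}\label{thm:gap}
Suppose that for some $A$, for all $x$ and all $r\ge1$,
\begin{equation}\label{eq:growth}
|B(x,r)|\le Ar^2\qquad\text{and}\qquad|B(x,2r)|\le A|B(x,r)| .
\end{equation}
Then for every $\beta>0$ there is $c=c(A,\beta)>0$ such that $\Pr^\xi_{\Lambda,\beta}[\,|T_x|>n\,]\le e^{-cn}$ for all $x$, all $n\geq 1$, all finite $\Lambda\supset B(x,n)$ and all $\xi$.
\end{thm}

\begin{proof}[Reduction of Theorem \ref{thm:main} to Theorems \ref{thm:network} and \ref{thm:gap}]
Let $\Gamma$ be transient and let $\rho$ be the wired boundary of $\Lambda$.
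By Rayleigh monotonicity and transitivity, $R(x,\rho)\le R(\Gamma)/\beta$ for all $x\in\Lambda$.
By Theorem \ref{thm:network}, $T_o$ reaches $\partial\Lambda$ with probability at least $1-6R(\Gamma)/\beta$.

A recurrent transitive graph is quasi-isometric to $\Z$ or to $\Z^2$ \cite[Theorem 5.13]{Woess}.
So it satisfies \eqref{eq:growth}, and Theorem \ref{thm:gap} applies.

In both cases the bounds pass to the limit, because the event $\{|T_o|>n\}$ depends on finitely many edges.
\end{proof}

\section{Probabilistic tools}

We use the basic theory of electrical networks freely; see \cite[Chapters 2 and 4]{LP}.

\subsection{Splitting a tree}

Given its vertex set, a component of the arboreal gas is a weighted uniform spanning tree.
Halberstam and Hutchcroft \cite{HH} based their study of infinite trees on this fact. We need a finite form of it.
For a connected vertex set $W$, let $R_W$ be the effective resistance in the network induced on $W$.

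\begin{lem}\label{lem:split}
Let $a\ne b$ be vertices of a network, and let $W$ be the vertex set of the component of $a$. Then
$$\E\big[R_W(a,b)\,;\,a\conn b\big]\le\Pr[a\nconn b].$$
In particular $\Pr[a\conn b]\le1/(1+R(a,b))$.
\end{lem}

\begin{proof}
Fix a connected set $W_0$ containing $a$ and $b$.
By Kirchhoff's formula, $R_{W_0}(a,b)$ is the weight of the two-component spanning forests of $W_0$ that separate $a$ from $b$, divided by the weight of the spanning trees of $W_0$.
So $R_{W_0}(a,b)\Pr[W=W_0]$ is the probability that $a$ and $b$ lie in different components whose union is $W_0$.
Sum over $W_0$. For the last claim use $R_W\ge R$.
\end{proof}

\subsection{Trifurcations}

The next lemma is a finite version of the Burton--Keane argument \cite{BK}, which was applied to forests in \cite{BCHS,HH}.

Let $\Lambda$ be a finite graph with degrees at most $\Delta$ and constant weight $\beta$.
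Form a network from it, either by identifying some vertices or by adding a ghost with $h\le1$.
We call the components of $F$ in this network {\bf classes}. A class may contain several trees.
Let $\mathcal T(y,s,r)$ be the event that the vertices $v\in B(y,s)$ with $|T_v|\ge r$ meet at least three classes.

\begin{lem}\label{lem:BK}
We have $\sum_y\Pr[\mathcal T(y,s,r)]\le C|\Lambda|/r$, where the sum is over all $y$ such that no vertex of $B(y,s)$ takes part in an identification.
The constant $C$ depends only on $\Delta$, $s$ and an upper bound for $\beta+1/\beta$.
\end{lem}

\begin{proof}
Let $b=(\Delta+1)^s$. We may assume that $r\ge2b$. Put $\ell=r/(2\Delta b)$.
Call $v$ a trifurcation if $T_v\setminus\{v\}$ has at least three components, or branches, of size at least $\ell$.

There are at most $|\Lambda|/\ell$ trifurcations.
Indeed, suppose that a tree has $k\ge1$ of them, and let $d_v$ denote degrees in the smallest subtree containing them all.
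Every leaf of this subtree is a trifurcation, so the sum of $d_v-2$ over the trifurcations is at most $-2$.
A trifurcation $v$ has at least $3-d_v$ branches of size at least $\ell$ that contain no trifurcation.
All these branches are disjoint, and there are more than $k$ of them.

On $\mathcal T(y,s,r)$, close every edge that meets $B=B(y,s)$.
A tree of size at least $r$ that met $B$ leaves at most $\Delta b$ pieces outside $B$, each adjacent to $B$, and one of them has size at least $\ell$.
We get three such pieces in different classes.
Open a spanning tree of $B$, and one edge from $B$ to each of the three pieces.
The result is a forest of the network with a trifurcation in $B$.
We changed only edges that meet $B$, and opened no ghost edge.
Hence $\Pr[\mathcal T(y,s,r)]\le C\,\Pr[B\text{ contains a trifurcation}]$. Now sum over $y$.
\end{proof}

\subsection{A random Schr\"odinger operator}

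Consider a connected network with vertex set $V$, and discard its loops.
Let $\beta_{xy}$ be the total weight between $x$ and $y$, and put $\beta_x=\sum_y\beta_{xy}$ and $|\beta|=\sum_e\beta_e$.
For $U\subset V$, let $\mathcal H_U$ be the set of positive definite $U\times U$ matrices whose off-diagonal entries are $-\beta_{xy}$.
The diagonal entries identify $\mathcal H_U$ with an open convex subset of $\R^U$.
For a matrix $K$ and vectors $\psi,a,b$, we write $K(a,b)=\sum a_xK_{xy}b_y$ and $\psi(a)=\sum a_x\psi_x$.

\begin{thm}[Sabot, Tarr\`es and Zeng {\cite[Theorem 1]{STZ}}]\label{thm:STZ}
For every $u\in(0,\infty)^V$,
$$ \int_{\mathcal H_V}e^{-\frac12\hat H(u,u)}(\det\hat H)^{-1/2}\prod_{x\in V}\frac{d\hat H_{xx}}{\sqrt{2\pi}}=\prod_{x\in V}\frac1{u_x}. $$
\end{thm}

To compare with \cite{STZ}, note that their $W_{xy}$, $2\beta_x$ and $\theta_x$ are our $\beta_{xy}$, $\hat H_{xx}$ and $u_x^2$.

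Fix a root $\rho\in V$, and put $U=V\setminus\{\rho\}$ and $\eta=(\beta_{x\rho})_{x\in U}$. For $H\in\mathcal H_U$ define
$$ K=H^{-1},\qquad\psi=K\eta,\qquad\cV(H)=\tfrac12\tr H+\tfrac12K(\eta,\eta)-\tfrac12\log\det H, $$
and set $\psi_\rho=1$.
Let $\Q$ be the probability measure on $\mathcal H_U$ with density proportional to $e^{-\cV}$. We write $\Q[\,\cdot\,]$ for expectations as well.

The next proposition is, in substance, the integral formula and the Ward identities of \cite{BCHS}, which are written there in the variables $\log\psi_x$.
We include a direct proof in the variables $H_{xx}$.

\begin{prop}\label{prop:rep}
We have
\begin{equation}\label{eq:Z}
Z=e^{|\beta|}\int_{\mathcal H_U}e^{-\cV(H)}\prod_{x\in U}\frac{dH_{xx}}{\sqrt{2\pi}} .
\end{equation}
For all $x,y\in U$, not necessarily distinct,
\begin{gather}
\Q[\psi_x]=\Pr[x\conn\rho],\qquad \Q[\psi_x\psi_y]=\Pr[x\conn\rho,\ y\conn\rho],\qquad\Q[\psi_x^3]=1,\label{eq:psi}\\
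\Q[K_{xy}]=\Pr[x\conn y,\ x\nconn\rho],\label{eq:K}\\
\Q\big[|K_{xy}|^{5/4}\big]\le C,\qquad\Q\big[e^{3H_{xx}/8}\big]\le8e^{\beta_x/2},\label{eq:mom}
\end{gather}
where $C$ is an absolute constant.
\end{prop}

\begin{proof}
Let $\nu$ be the probability measure on $\mathcal H_V$ given by Theorem \ref{thm:STZ} with $u=1$.
Write $\hat H=L+\operatorname{diag}(k)$, where $L$ is the Laplacian of the network.
For small $s\in\R^V$, take $u_x=\sqrt{1-2s_x}$ in the theorem. This gives
$$ \int e^{\sum_x s_xk_x}\,d\nu=\exp\Big(\tfrac12\sum_{e=xy}\beta_e(u_x-u_y)^2\Big)\prod_x\frac1{u_x}. $$
Modulo the squares $s_x^2$, the right side is $\prod_x(1+s_x)\prod_{e=xy}(1-\beta_es_xs_y)$.
Hence $\int\prod_{x\in S}k_x\,d\nu$ is the sum of $\prod_e(-\beta_e)$ over all partial matchings of $S$.

By the matrix-tree theorem, $\det\hat H$ is the sum of $\prod_{x\in S}k_x\prod_{e\in F}\beta_e$ over forests $F$ and sets $S$ that contain exactly one vertex of each component.
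Integrate, and add the edges of the matching to $F$.
We obtain a sum over forests in which each component carries either one marked vertex, with sign $+$, or one marked edge, with sign $-$.
A tree has one more vertex than it has edges, so $\int\det\hat H\,d\nu=Z$. In other words,
\begin{equation}\label{eq:hatZ}
Ze^{-|\beta|}=\int_{\mathcal H_V}(\det\hat H)^{1/2}e^{-\frac12\tr\hat H}\prod_{x\in V}\frac{d\hat H_{xx}}{\sqrt{2\pi}} .
\end{equation}

Let $\hat H$ have density proportional to this integrand.
Let $H$ be its restriction to $U$, and let $\gamma_\rho=\hat H_{\rho\rho}-K(\eta,\eta)$ be the Schur complement.
Then $\det\hat H=\gamma_\rho\det H$, and $\int_0^\infty\gamma^{1/2}e^{-\gamma/2}d\gamma=\sqrt{2\pi}$.
This proves \eqref{eq:Z}. It also shows that $H$ has law $\Q$, and that $\gamma_\rho$ is an independent $\chi^2$ variable with three degrees of freedom.
In particular $1/\gamma_\rho$ has mean $1$ and a finite moment of order $5/4$.
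Block inversion gives
\begin{equation}\label{eq:block}
\hat H^{-1}_{\rho\rho}=1/\gamma_\rho,\qquad\hat H^{-1}_{x\rho}=\psi_x/\gamma_\rho,\qquad\hat H^{-1}_{xy}=K_{xy}+\psi_x\psi_y/\gamma_\rho .
\end{equation}
The law of $\hat H$ does not depend on the root, so every $\hat H^{-1}_{xx}$ has the law of $1/\gamma_\rho$.
Hence $\Q[\psi_x^2]\le1$. Since $K_{xy}^2\le K_{xx}K_{yy}$, the first bound in \eqref{eq:mom} follows too.
For the second, multiply row and column $x$ of $\hat H$ by $1/2$ and change variables in \eqref{eq:hatZ}.
This gives $\Q[e^{3H_{xx}/8}]=8e^{\beta_x/2}Z'/Z$, where $Z'\le Z$ is the partition function with the weights at $x$ halved.

Next, add an edge of weight $\eps a_x\ge0$ from each $x\in U$ to $\rho$.
Each component $T$ of $F$ not containing $\rho$ can use at most one new edge. So \eqref{eq:Z} gives, with $a(T)=\sum_{x\in T}a_x$,
$$ \Q\big[e^{-\eps\psi(a)-\eps^2K(a,a)/2}\big]=e^{-\eps a(U)}\,\E\prod_{T\not\ni\rho}\big(1+\eps a(T)\big). $$
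Expand to second order as $\eps\downarrow0$, which is justified because $\psi(a)^2$ and $K(a,a)$ are integrable and $\psi\geq 0$ (see \eqref{eq:walks} below).
We get $\Q[\psi_x]=\Pr[x\conn\rho]$ and
$$ \Q[\psi_x\psi_y]-\Q[K_{xy}]=\Pr[x\conn\rho,\ y\conn\rho]-\Pr[x\conn y,\ x\nconn\rho]. $$
The first of these identities and \eqref{eq:block}, both used with root $y$, show that $\hat H^{-1}_{xy}$ has mean $\Pr[x\conn y]$.
By \eqref{eq:block} with root $\rho$, this says that $\Q[\psi_x\psi_y]+\Q[K_{xy}]=\Pr[x\conn y]$.
The formulas for $\Q[\psi_x\psi_y]$ and $\Q[K_{xy}]$ follow.

Finally, condition on $(H_{yy})_{y\ne x}$ and take the Schur complement at $x$.
The variable $\sigma=1/K_{xx}$ differs from $H_{xx}$ by a constant, and $\det H$ is proportional to $\sigma$.
For some constant $w>0$ we have $\psi_x=w/\sigma$ and $K(\eta,\eta)=\text{const}+w^2/\sigma$.
So $\sigma$ has density proportional to $\sigma^{1/2}e^{-(\sigma+w^2/\sigma)/2}$.
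Thus $t=\log\psi_x$ has density proportional to $e^{-3t/2-w\cosh t}$, and the substitution $t\mapsto-t$ gives $\Q[e^{3t}]=1$.
\end{proof}

By the Perron--Frobenius theorem, the Neumann series for $H^{-1}$ around the diagonal of $H$ converges. Thus $K$ has nonnegative entries, and
\begin{equation}\label{eq:walks}
\psi_x=\sum_{x=x_0,x_1,\dots,x_l=\rho}\ \prod_{i=0}^{l-1}\frac{\beta_{x_ix_{i+1}}}{H_{x_ix_i}}>0,
\end{equation}
where the sum is over walks stopped at $\rho$.
The equation $H\psi=\eta$ says that $H_{xx}\psi_x=\sum_{y\in V}\beta_{xy}\psi_y$. It follows that for every $u$ with $u_\rho=0$,
$$ H(\psi u,\psi u)=\cE(u,u):=\sum_{e=xy}\beta_e\psi_x\psi_y(u_x-u_y)^2 . $$
So $g_{xy}:=K_{xy}/(\psi_x\psi_y)$ is the Green function, grounded at $\rho$, of the network with conductances $\beta_e\psi_x\psi_y$.
Let $\mu$ be a probability measure on $U$, and let $i$ be the unit current from $\mu$ to $\rho$ in the original network. Thomson's principle gives
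\begin{equation}\label{eq:thomson}
g(\mu,\mu)\le\sum_{e=yz}\frac{i_e^2}{\beta_e}\cdot\frac1{\psi_y\psi_z}.
\end{equation}

\subsection{Convexity}

To use \eqref{eq:thomson} we need negative moments of $\psi$. They come from two observations.
\begin{itemize}
\item $\cV$ is jointly convex in $(H,\eta)$, because $-\log\det H$ and $H^{-1}(\eta,\eta)$ are convex.
\item For every probability measure $\mu$ on $U$, $\log\psi(\mu)$ is convex in $H$, because \eqref{eq:walks} is a sum of log-convex functions.
\end{itemize}
Convexity was used for a hyperbolic sigma model by Spencer and Zirnbauer \cite{SZ}, in the variables $\log\psi_x$.
For forests the determinant enters with the opposite sign, and it is the passage to the variables $H_{xx}$ that produces convexity.

We use two classical results.
Pr\'ekopa's theorem \cite{Pre} states that marginals of log-concave functions are log-concave.
The Brascamp--Lieb inequality (\cite{BL}; see \cite[Section 2]{BoL} for convex domains) concerns a probability density proportional to $e^{-\cV}$ on an open convex set, with $\cV$ smooth and $\cV''$ positive definite.
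It states that $\Var(f)$ is at most the mean of $(\cV'')^{-1}(\nabla f,\nabla f)$, for every smooth square integrable $f$.

\begin{cor}\label{cor:convex}
Let $\mu$ be a probability measure on $U$ and let $Y=\psi(\mu)$.
\begin{enumerate}
\item $\log Z$ is a concave function of $\eta$.
\item The function $s\mapsto\Q[Y\le e^s]$ is log-concave.
\item If $a>0$, $k\ge1$ and $\Q[(Y-a)^2]\le4^{-k}a^2/10$, then $\Q[Y^{-k}]\le2(2/a)^k$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1) apply Pr\'ekopa's theorem to \eqref{eq:Z}.
For (2) apply it to $e^{-\cV(H)}$ restricted to the convex set $\{(H,s):\log Y\le s\}$.

For (3) put $\eps=4^{-k}/10$. Chebyshev's inequality gives $\Q[Y\le2a]\ge1-\eps$ and $\Q[Y\le a/2]\le4\eps$.
By (2), $\Q[Y\le4^{-j}a/2]\le4\eps(5\eps)^j$ for all $j\ge0$. Therefore
\[ \Q\big[(a/2Y)^k\big]\le1+\sum_{j\ge0}4^{k(j+1)}\,4\eps(5\eps)^j\le2. \qedhere \]
\end{proof}

\begin{rem}
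Part (1) is a special case of the log-concavity of the independent set polynomial of a matroid \cite{ALOV,BH}.
The principle behind (3), that the variance of a convex function controls its lower tail, appears for Gaussian measures in \cite{PV}.
\end{rem}

\section{Proof of Theorem \ref{thm:main}}

By the reduction in the introduction, two cases remain:
\begin{itemize}
\item Case 1: networks of small resistance (Theorem \ref{thm:network}).
\item Case 2: graphs of at most quadratic growth (Theorem \ref{thm:gap}).
\end{itemize}

\subsection{Small resistance}

The lower bound in Theorem \ref{thm:network} is Lemma \ref{lem:split}.
Put $\eps_0=4^{-6}/10$. We claim that in every connected network,
\begin{equation}\label{eq:boot}
\max_x\Pr[x\nconn\rho]\le\eps_0\quad\Longrightarrow\quad\Pr[x\nconn\rho]\le6R(x,\rho)\ \text{ for all }x .
\end{equation}
Indeed, \eqref{eq:psi} gives $\Q[(\psi_y-1)^2]=\Pr[y\nconn\rho]\le\eps_0$.
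So $\Q[\psi_y^{-6}]\le128$ for every $y$, by Corollary \ref{cor:convex}.
Since $\Q[\psi_x^3]=1$, H\"older's inequality with exponents $\frac32,6,6$ gives
$$ \Q\big[\psi_x^2/(\psi_y\psi_z)\big]\le128^{1/3}<6\qquad\text{for all }x,y,z . $$
Now use \eqref{eq:K}, and \eqref{eq:thomson} with $\mu=\delta_x$:
$$ \Pr[x\nconn\rho]=\Q[K_{xx}]=\Q[\psi_x^2g_{xx}]\le6\sum_e\frac{i_e^2}{\beta_e}=6R(x,\rho). $$
This proves \eqref{eq:boot}.

Multiply all weights by $\lambda\ge1$, and let $\eps(\lambda)$ be the resulting value of $\max_x\Pr[x\nconn\rho]$.
This is a continuous function of $\lambda$.
It tends to $0$ as $\lambda\to\infty$, because the measure then concentrates on spanning trees.
Resistances decrease with $\lambda$, so by \eqref{eq:boot} the function takes no value in the nonempty interval $(6\cdot10^{-6},\eps_0]$.
Hence $\eps(1)\le\eps_0$, and \eqref{eq:boot} gives Theorem \ref{thm:network}. \qed

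\subsection{At most quadratic growth}

The idea is that large trees occupy a small fraction of space, so in two dimensions they conduct poorly.
By Lemma \ref{lem:split}, a poor conductor is much more likely to appear in two pieces than in one.

Assume \eqref{eq:growth} and fix $\beta$. Constants $C$ depend only on $A$ and $\beta$.
The degrees are at most $A$.
An {\bf $s$-net} of a set is a maximal subset whose points are at mutual distance at least $s$.
By doubling, for each $t$ the number of points of an $s$-net in a ball of radius $ts$ is bounded independently of $s$.

Write $\E^\xi_{x,r}$ for expectation under $\Pr^\xi_{B(x,6r),\beta}$.
We will use the following Markov property, which is immediate from the definition.
If $\Lambda'\subset\Lambda$, then under $\Pr^\xi_{\Lambda,\beta}$, given the edges not contained in $\Lambda'$, the remaining edges have law $\Pr^{\xi'}_{\Lambda',\beta}$ for some $\xi'$.

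\begin{lem}\label{lem:sparse}
Let $X=\#\{v\in B(x,4r):|T_v|\ge r\}$. Then $\delta(r):=r^{-2}\sup_{x,\xi}\E^\xi_{x,r}[X]$ tends to $0$ as $r\to\infty$.
\end{lem}

\begin{proof}
Fix $s$ and let $r\ge2s$. Take $y\in B(x,4r)$, and take $u,v\in B=B(y,s)$ at distance $d\ge1$.
The function $z\mapsto\log(1+\min\{\operatorname{dist}(u,z),d\})$ is constant on $\partial B(x,6r)$.
By \eqref{eq:growth}, its Dirichlet energy is at most $C\log(1+d)$.
So $R(u,v)\ge C^{-1}\log(1+d)$ for every $\xi$.
By Lemma \ref{lem:split}, $u$ and $v$ are in the same class with probability at most $C/\log(1+d)$.
Since $|B|\ge s$ and the degrees are bounded, the expected number of pairs $(u,v)\in B^2$ in the same class is at most $\eps(s)|B|^2$.
Here $\eps(s)\to0$ as $s\to\infty$, uniformly in $x,y,r,\xi$.

Let $X_y=\#\{v\in B:|T_v|\ge r\}$.
Off the event $\mathcal T(y,s,r)$ these vertices lie in at most two classes, so $X_y^2$ is at most twice the number of pairs just considered. Therefore
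$$ \E^\xi_{x,r}[X_y]\le|B(y,s)|\big(\sqrt{2\eps(s)}+\Pr[\mathcal T(y,s,r)]\big). $$
Sum over $y$ in an $s$-net of $B(x,4r)$. The balls $B(y,s)$ cover $B(x,4r)$ and have bounded overlap.
By Lemma \ref{lem:BK} we get $\E^\xi_{x,r}[X]\le C\sqrt{\eps(s)}\,r^2+C_sr$, where $C_s$ also depends on $s$.
Let $r\to\infty$ and then $s\to\infty$.
\end{proof}

Let $\Ann(x;r,r')$ be the subgraph induced on $\{v:r\le\operatorname{dist}(x,v)\le r'\}$.
A {\bf crossing} of this annulus is a component of $F\cap\Ann(x;r,r')$, taken without identifications, that meets both bounding spheres.
Let $N(x,r)$ be the number of crossings of $\Ann(x;r,6r)$, and set
$$ \alpha(r)=\sup_{x,\xi}\E^\xi_{x,r}[N(x,r)]\le36Ar^2 . $$

\begin{lem}\label{lem:rec}
If $r$ is a multiple of $12$, then $\alpha(r)\le C\sqrt{\delta(r)}\;\alpha(r/12)$.
\end{lem}

\begin{proof}
Fix $x$ and $\xi$, and write $\E=\E^\xi_{x,r}$.
Let $\mathcal A$ be the set of crossings of $\Ann(x;r,2r)$, and let $\mathcal B$ be the set of crossings of $\Ann(x;5r,6r)$.

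Take an $(r/12)$-net of the sphere of radius $3r/2$ around $x$.
Every element of $\mathcal A$ passes within $r/12$ of a net point $y$, and so contains a crossing of $\Ann(y;r/12,r/2)$.
Hence $|\mathcal A|\le\sum_yN(y,r/12)$, with boundedly many terms.
The same holds for $\mathcal B$, using the sphere of radius $11r/2$.
The balls $B(y,r/2)$ used for $\mathcal A$ are disjoint from those used for $\mathcal B$. So the Markov property gives
\begin{equation}\label{eq:arms}
\E\big[|\mathcal A||\mathcal B|\big]\le C\alpha(r/12)^2 .
\end{equation}

Now condition on the edges contained in $B(x,2r)$ and on those contained in $\Ann(x;5r,6r)$.
The other edges form the arboreal gas on a network $\mathcal N$, obtained by making the identifications $\xi$, contracting the revealed open edges and deleting the revealed closed ones.
Each vertex of $\mathcal N$ is a subset of $B(x,2r)$, or a subset of $\Ann(x;5r,6r)$, or a single vertex between the two.
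The sets $\mathcal A$ and $\mathcal B$ are now determined, and each of their elements lies inside one vertex of $\mathcal N$.

Let $\varphi$ equal $0$ on $B(x,3r)$, equal $1$ outside $B(x,4r)$, and be affine in $\operatorname{dist}(x,\cdot)$ on $\Ann(x;3r,4r)$, with slope $1/r$.
It is well defined on $\mathcal N$.
For the vertex set $W$ of a component of the forest on $\mathcal N$, let $\kappa(W)$ be the Dirichlet energy of $\varphi$ on the network induced on $W$.
If $a\in\mathcal A$ and $b\in\mathcal B$ both lie in $W$, then $R_W(a,b)\ge1/\kappa(W)$ by the Dirichlet principle.

Let $n(W)$ be the number of crossings of $\Ann(x;r,6r)$ that lie in $W$. Below we sum only over those $W$ with $n(W)\ge1$.
Each such crossing contains an element of $\mathcal A$ and an element of $\mathcal B$, and different crossings are disjoint.
So $W$ contains at least $n(W)^2$ pairs $(a,b)\in\mathcal A\times\mathcal B$.
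Apply Lemma \ref{lem:split} in $\mathcal N$ to every pair, sum, and remove the conditioning:
\begin{equation}\label{eq:pairs}
\E\Big[\sum_W\frac{n(W)^2}{\kappa(W)}\Big]\le\E\big[|\mathcal A||\mathcal B|\big].
\end{equation}

An edge contributing to $\kappa(W)$ has both endpoints in $W\cap\Ann(x;3r,4r)$, and contributes at most $\beta/r^2$.
Such an endpoint $v$ is joined by an open path of $\Gamma$ to $B(x,2r)$ or to $\Ann(x;5r,6r)$, so $|T_v|\ge r$.
Thus $\sum_W\kappa(W)\le CX/r^2$.
Since $N(x,r)=\sum_Wn(W)$, the Cauchy--Schwarz inequality together with \eqref{eq:arms} and \eqref{eq:pairs} gives
\[ \E[N(x,r)]^2\le\E\Big[\sum_W\kappa(W)\Big]\,\E\Big[\sum_W\frac{n(W)^2}{\kappa(W)}\Big]\le C\delta(r)\,\alpha(r/12)^2. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
By the two lemmas, $\alpha(12^j)\to0$ as $j\to\infty$.
Fix a small $\eps>0$, an $r$ with $\alpha(r)\le\eps$, and an $r$-net of $\Gamma$.
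Declare two net points adjacent if they are within distance $3r$.
The resulting graph has degrees bounded independently of $r$.

Let $n$ be large compared with $r$, and suppose that $|T_x|>n$.
Take a subtree of $T_x$ that contains $x$ and has $\lceil n/2\rceil$ vertices.
Every net point $y$ within distance $r$ of this subtree has $B(y,6r)\subset\Lambda$.
It also has $N(y,r)\ge1$, because the subtree does not fit in $B(y,6r)$.
These points form a connected set of size at least $k=\lceil n/(2Ar^2)\rceil$, which contains a fixed net point nearest to $x$.

There are at most $C^k$ connected sets of $k$ net points containing that point.
Each of them contains at least $k/C$ points whose balls of radius $6r$ are disjoint.
By the Markov property, $\Pr^\xi_{\Lambda,\beta}[\,|T_x|>n\,]\le C^k\eps^{k/C}$, with $C$ independent of $r$.
For $\eps$ small enough this is at most $e^{-k}$.
The finitely many remaining $n$ are covered by decreasing $c$, since $x$ is isolated with probability at least $(1+\beta)^{-A}$.
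\end{proof}

\section{Amenable graphs: proof of Theorem \ref{thm:cont}}

The proof of Theorem \ref{thm:network} started from the concentration of a single $\psi_x$, which is available only for large $\beta$.
Here we show that averages $\psi(\mu)$ are concentrated whenever $\theta>0$. Define
$$ D(\mu)=\Q[K(\mu,\mu)]-\Var_\Q\big(\psi(\mu)\big). $$
The first lemma holds in any connected rooted network.

\begin{lem}\label{lem:deficit}
We always have $D(\mu)\ge0$. Moreover, for all $a,\eps>0$ there is $\delta(a,\eps)>0$, independent of the network, with the following property.
If $\Pr[x\conn\rho]\ge a$ on the support of $\mu$ and $D(\mu)\le\delta(a,\eps)$, then $\Q[K(\mu,\mu)]\le\eps$.
\end{lem}

\begin{proof}
Let $Y=\psi(\mu)$. Differentiating in the diagonal entries of $H$ gives
$$ \partial_x\partial_y\cV=\psi_xK_{xy}\psi_y+\tfrac12K_{xy}^2,\qquad\partial_xY=-\psi_x(K\mu)_x . $$
Write $(\cV'')^{-1}(\nabla Y,\nabla Y)=\sup_v\{2K(\psi v,\mu)-\cV''(v,v)\}$ and complete the square.
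With $\pi=\psi\mu$ and $z=\psi^2v$, the supremum equals $K(\mu,\mu)-J$, where
$$ J=\inf_z\Big\{g(z-\pi,z-\pi)+\tfrac12\sum_{x,y}z_xz_yg_{xy}^2\Big\}\ge0 . $$
The Brascamp--Lieb inequality gives $D(\mu)\ge\Q[J]\geq 0$.

We bound $J$ from below. Let $u=\min\{g\pi,1\}$ and $I=\sum_x\pi_xu_x$. Note that $0<I\le\sum_x\pi_x=Y$.
Truncation is monotone and $1$-Lipschitz, so $\cE(u,u)\le\cE(u,g\pi)=I$.
Since $0\le u\le1$, also $\cE(u^2,u^2)\le4I$.
The matrix $g$ is the inverse of $\cE$, so by Cauchy--Schwarz $g-uu^{\mathsf T}/I$ is positive semidefinite.
Cauchy--Schwarz and the Schur product theorem now give, respectively,
$$ \Big(\sum_x(\pi_x-z_x)u_x^2\Big)^2\le4I\,g(z-\pi,z-\pi),\qquad\Big(\sum_xz_xu_x^2\Big)^2\le I^2\sum_{x,y}z_xz_yg_{xy}^2 . $$
Hence $(\sum_x\pi_xu_x^2)^2\le(4I+2I^2)J$.
On the other hand $\sum_x\pi_xu_x^2\ge I^2/Y$. So $I^3\le JY^2(4+2Y)$.
Since $\Q[Y]\le1$ and $\Q[Y^2]\le1$, H\"older's inequality yields
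\begin{equation}\label{eq:I}
\sum_x\mu_x\,\Q\big[\min\{(K\mu)_x,\psi_x\}\big]=\Q[I]\le\big(6D(\mu)\big)^{1/3}.
\end{equation}

It remains to remove $\psi_x$ from the minimum.
On the support of $\mu$ we have $a\le\Q[\psi_x]=\Q[\psi_x^2]\le1$.
The Paley--Zygmund inequality gives $\Q[\psi_x\le a/2]\le1-a/4$, and Markov's inequality gives $\Q[\psi_x\le8/a]\ge1-a/8$.
By Corollary \ref{cor:convex}(2), $\Q[\psi_x\le t]\le Ct^c$ for all $t\in(0,1)$, with $C,c>0$ depending only on $a$.
So if $x$ has law $\mu$ and is independent of $H$, then \eqref{eq:I} shows that $(K\mu)_x>t$ with probability at most
$$ q=Ct^c+\big(6D(\mu)\big)^{1/3}/t . $$
By \eqref{eq:mom} and H\"older's inequality, $\Q[K(\mu,\mu)]\le t+Cq^{1/5}$.
Choose $t$ small, and then $\delta$ small.
\end{proof}

We return to the setting of Theorem \ref{thm:cont}, and let $\Delta$ be the degree of $\Gamma$.
Fix isomorphisms between growing balls of $\Gamma$ and of $\Gamma_n$, so that a finite set $S$ of vertices of $\Gamma$ is also a subset of $\Gamma_n$ for large $n$.
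Let $\mu_S$ be the uniform measure on $S$, and let $\partial_ES$ be its edge boundary.

Let $|S|\,w_S(\beta,h)$ be the logarithm of the partition function of the graph induced on $S$, with a ghost. In any network,
\begin{equation}\label{eq:deriv}
\partial\log Z/\partial\beta_e=\Pr[x\nconn y]\in[0,1]\qquad\text{for }e=xy .
\end{equation}
So the functions $w_S$ are uniformly Lipschitz on $[0,\infty)^2$, and they vanish at the origin.
By Corollary \ref{cor:convex} they are concave in $h$.
Choose sets $S_i$ with $|\partial_ES_i|/|S_i|\to0$ along which $w_{S_i}$ converges locally uniformly, to a function $w$. Define
$$ m(\beta,k)=1-\frac{w(\beta,k)-w(\beta,0)}k,\qquad\theta(\beta)=\lim_{k\downarrow0}m(\beta,k)=\inf_{k>0}m(\beta,k). $$
We will see that this is the function $\theta$ of the theorem. As an infimum of continuous functions, it is upper semicontinuous.

For $k\ge-h$, let $\Phi(k)$ be the logarithm of the partition function of $\Gamma_n$ with ghost weights $h+k$ on $S$ and $h$ elsewhere.
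Then $\Phi$ is concave, and $\Phi'(0)=|S|(1-M_n(\beta,h))$.
If the edges of $\partial_ES$ are deleted, $\rho$ becomes a cut vertex and the partition function factorizes. So by \eqref{eq:deriv},
\begin{equation}\label{eq:Phi}
\Big|\Phi(k)-\Phi(0)-|S|\big(w_S(\beta,h+k)-w_S(\beta,h)\big)\Big|\le\beta|\partial_ES| .
\end{equation}
Take $k=-h$ and $S=S_i$, and use concavity. This gives
\begin{equation}\label{eq:lower}
\liminf_{n\to\infty}M_n(\beta,h)\ge m(\beta,h)\ge\theta(\beta).
\end{equation}

\begin{lem}\label{lem:seq}
Let $n_j\to\infty$, $\beta_j\to\beta>0$ and $0<h_j\to0$. Use the index $j$ for quantities at these parameters, and suppose that $M_j\to M$. Then:
\begin{enumerate}
\item $M\le\theta(\beta)$, and $\limsup_i\limsup_jD_j(\mu_{S_i})\le\theta(\beta)-M$.
\item $\liminf_j\Pr_j[\,|T_o|\ge r\,]\ge\theta(\beta)$ for every $r$.
\item If $\lim_i\limsup_j\Q_j[K(\mu_{S_i},\mu_{S_i})]=0$, then $\lim_{r\to\infty}\limsup_j\Pr_j[\,|T_o|\ge r\,]\le M$.
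\end{enumerate}
\end{lem}

\begin{proof}
(1) For $k>0$, concavity gives $\Phi(k)-\Phi(0)\le k|S|(1-M_j)$.
Apply \eqref{eq:Phi} with $S=S_i$, and let $j\to\infty$, then $i\to\infty$, then $k\downarrow0$. We get $M\le\theta(\beta)$.

For $y\in S$ put
$$ M^y=\sum_{x}\mu_S(x)\,\Pr_j[\,x\conn y\text{ or }x\conn\rho\mid y\nconn\rho\,]. $$
Conditioning on $y\nconn\rho$ gives the arboreal gas on the network in which $y$ is identified with $\rho$.
Let $\Phi^y$ be the analogue of $\Phi$ for that network. It is concave, with derivative $|S|(1-M^y)$ at $0$.
The difference $\Phi^y(k)-\Phi(k)$ is the logarithm of the probability that $y\nconn\rho$, so it lies between $-(\beta_j\Delta+h_j+k)$ and $0$.
The preceding argument therefore also gives
$$\limsup_i\limsup_j\max_{y\in S_i}M^y\le\theta(\beta).$$
The claim follows, because by \eqref{eq:psi} and \eqref{eq:K},
\begin{align*}
D_j(\mu_S)&=\sum_{x,y}\mu_S(x)\mu_S(y)\big(\Pr_j[x\conn y,\ y\nconn\rho]-\Pr_j[x\conn\rho,\ y\conn\rho]+M_j^2\big)\\
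&=(1-M_j)\sum_y\mu_S(y)\,(M^y-M_j).
\end{align*}

(2) Let $0<k<1/r$. By Jensen's inequality and $\log(1+t)\ge t(1-t)$,
$$ \Phi(k)-\Phi(0)=\log\E_j\prod_{T\nconn\rho}\big(1+k|T\cap S|\big)\ge k(1-kr)\,|S|\,\Pr_j[\,|T_o|<r,\ o\nconn\rho\,]. $$
Given $F\cap\Gamma_n$, a tree $T$ is joined to $\rho$ with probability $h|T|/(1+h|T|)$.
So $\Pr_j[\,|T_o|<r,\ o\conn\rho\,]\le h_jr\to0$.
Now use \eqref{eq:Phi}, and take limits in the same order as in (1).

(3) Choose $s$ with $S\subset B(o,s)$. By Lemma \ref{lem:BK} and transitivity, $\Pr_j[\mathcal T(o,s,r)]\le C_s/r$ for large $j$.
Off this event, the set $\{x\in S:|T_x|\ge r,\ x\nconn\rho\}$ meets at most two trees.
Its $\mu_S$-measure is then at most $(2\sum_{T\nconn\rho}\mu_S(T)^2)^{1/2}$. By \eqref{eq:K},
$$ \Pr_j[\,|T_o|\ge r\,]\le M_j+\sqrt{2\,\Q_j[K(\mu_S,\mu_S)]}+C_s/r . $$
Take $S=S_i$, and let $j$, then $r$, then $i$ tend to infinity.
\end{proof}

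\begin{proof}[Proof of Theorem \ref{thm:cont}]
By \eqref{eq:lower} and Lemma \ref{lem:seq}(1), both limits in the statement equal $\theta(\beta)$.

Consider a subsequential local limit as in the statement.
By a diagonal argument, it is the limit along a sequence as in Lemma \ref{lem:seq}, with $\beta_j=\beta$ and $M=\theta(\beta)$.
Part (1) gives $\lim_i\limsup_jD_j(\mu_{S_i})=0$, and the hypothesis of part (3) follows.
Indeed, if $M>0$ this is Lemma \ref{lem:deficit}, and if $M=0$ we use $\Var_{\Q_j}(\psi(\mu))\le\Q_j[\psi_o^2]=M_j$.
Parts (2) and (3) now give $\Pr[\,|T_o|=\infty\,]=\theta(\beta)$.

It remains to prove lower semicontinuity at a point $\beta$ where $\theta:=\theta(\beta)>0$.

Let $L_n$ and $L$ be the Laplacians of $\Gamma_n$ and $\Gamma$.
The Green function of our network, grounded at the ghost, is $(\beta L_n+h)^{-1}$.
By the Neumann series its entries decrease in $h$, and they converge to those of $(\beta L+h)^{-1}$ as $n\to\infty$.
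If $\Gamma$ were recurrent, $R(o,\rho)$ would diverge as $n\to\infty$ and then $h\downarrow0$, and Lemma \ref{lem:split} would give $\theta=0$.
So $\Gamma$ is transient.
Its Green function $L^{-1}(x,y)$ tends to $0$ as $\operatorname{dist}(x,y)\to\infty$, because the transition probabilities satisfy $p_t(x,y)\le p_{2\lfloor t/2\rfloor}(o,o)$. Hence
\begin{equation}\label{eq:green}
L^{-1}(\mu_{S_i},\mu_{S_i})\to0\qquad\text{as }i\to\infty .
\end{equation}

Suppose that lower semicontinuity fails. Then there are $\delta>0$ and $\beta_j\to\beta$ with $\theta(\beta_j)<\theta-\delta$ for all $j$.
Put $a=\theta/2$ and $\eps=4^{-4}a^2/10$.
After decreasing $\delta$, we may assume that $\delta\le a$ and $2\delta\le\delta(a,\eps)$.

Choose $0<h_j^-\to0$ with $\limsup_nM_n(\beta_j,h_j^-)<\theta-\delta$.
For each fixed $h$ we have $m(\beta_j,h)\to m(\beta,h)\ge\theta$.
So by \eqref{eq:lower} there are $h_j^+\to0$ with $\liminf_nM_n(\beta_j,h_j^+)>\theta-\delta$ for all large $j$.
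Choose $n_j\geq j$ so large that both strict inequalities hold for $M_{n_j}$, and that
\begin{equation}\label{eq:res}
(\beta_jL_{n_j}+h_j^-)^{-1}(x,y)\le\beta_j^{-1}L^{-1}(x,y)+1/j\qquad\text{for all }x,y\in B(o,j).
\end{equation}
The function $h\mapsto M_n(\beta_j,h)$ is continuous, and it is nondecreasing by Corollary \ref{cor:convex}(1).
So there is $h_j\in[h_j^-,h_j^+]$ with $M_j=\theta-\delta$ exactly. We work along this sequence.

By Lemma \ref{lem:seq}(1), there is a fixed set $S$ with $D_j(\mu_S)\le2\delta$ for all large $j$.
By Lemma \ref{lem:deficit}, the variance of $\psi(\mu_S)$ is at most $\eps$. Its mean is $M_j\ge a$.
Corollary \ref{cor:convex}(3) then bounds $\Q_j[\psi(\mu_S)^{-4}]$ uniformly in large $j$.

For neighbors $x,y$ in $\Gamma_{n_j}$, the equation $H\psi=\eta$ gives $\psi_y\le\psi_xH_{xx}/\beta_j$.
Apply this along fixed paths from $o$ to the points of $S$.
By \eqref{eq:mom}, the ratio $\psi(\mu_S)/\psi_o$ has a fourth moment bounded uniformly in $j$.
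By Cauchy--Schwarz and transitivity, there is $C_0$ such that $\Q_j[\psi_x^{-2}]\le C_0$ for all $x$ and all large $j$.

The constant $C_0$ is now fixed, and we pass to much larger sets. By \eqref{eq:thomson} and \eqref{eq:res},
$$ \limsup_j\Q_j[g(\mu_{S_i},\mu_{S_i})]\le C_0\,\beta^{-1}L^{-1}(\mu_{S_i},\mu_{S_i}), $$
which tends to $0$ by \eqref{eq:green}.
For $t>0$ we have $K_{xy}\le t^2g_{xy}$ unless $\max\{\psi_x,\psi_y\}>t$, an event of probability at most $2/t$.
So by \eqref{eq:mom} and H\"older's inequality,
$$ \Q_j[K(\mu_{S_i},\mu_{S_i})]\le t^2\,\Q_j[g(\mu_{S_i},\mu_{S_i})]+Ct^{-1/5}. $$
Letting $j$, then $i$, then $t$ tend to infinity verifies the hypothesis of Lemma \ref{lem:seq}(3).
Parts (2) and (3) of that lemma give $\theta\le M=\theta-\delta$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALOV} N. Anari, K. Liu, S. Oveis Gharan and C. Vinzant, Log-concave polynomials III: Mason's ultra-log-concavity conjecture for independent sets of matroids. {\em Proc. Amer. Math. Soc.} 152 (2024).

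\bibitem{BCH} R. Bauerschmidt, N. Crawford and T. Helmuth, Percolation transition for random forests in $d\ge3$. {\em Invent. Math.} 237 (2024).

\bibitem{BCHS} R. Bauerschmidt, N. Crawford, T. Helmuth and A. Swan, Random spanning forests and hyperbolic symmetry. {\em Comm. Math. Phys.} 381 (2021).

\bibitem{BS} I. Benjamini and O. Schramm, Percolation beyond $\Z^d$, many questions and a few answers. {\em Electron. Commun. Probab.} 1 (1996).

\bibitem{BoL} S. G. Bobkov and M. Ledoux, From Brunn--Minkowski to Brascamp--Lieb and to logarithmic Sobolev inequalities. {\em Geom. Funct. Anal.} 10 (2000).

\bibitem{BH} P. Br\"and\'en and J. Huh, Lorentzian polynomials. {\em Ann. of Math.} 192 (2020).

\bibitem{BL} H. J. Brascamp and E. H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems. {\em J. Funct. Anal.} 22 (1976).

\bibitem{BK} R. M. Burton and M. Keane, Density and uniqueness in percolation. {\em Comm. Math. Phys.} 121 (1989).

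\bibitem{CJSSS} S. Caracciolo, J. L. Jacobsen, H. Saleur, A. D. Sokal and A. Sportiello, Fermionic field theory for trees and forests. {\em Phys. Rev. Lett.} 93 (2004).

\bibitem{DGS} Y. Deng, T. M. Garoni and A. D. Sokal, Ferromagnetic phase transition for the spanning-forest model ($q\to0$ limit of the Potts model) in three or more dimensions. {\em Phys. Rev. Lett.} 98 (2007).

\bibitem{DHY} J. Ding, F. Huang and P. Yang, Exponential decay for the two-dimensional Heisenberg model. arXiv:2611.04908.

\bibitem{DERST} S. Diskin, P. Easo, R. Ramanan Radhakrishnan, B. Sudakov and V. Tassion, Supercritical sharpness of percolation. arXiv:2603.03257.

\bibitem{DGRSY} H. Duminil-Copin, S. Goswami, A. Raoufi, F. Severo and A. Yadin, Existence of phase transition for percolation using the Gaussian free field. {\em Duke Math. J.} 169 (2020).

\bibitem{Easo} P. Easo, The wired arboreal gas on regular trees. {\em Electron. Commun. Probab.} 27 (2022).

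\bibitem{EST} P. Easo, F. Severo and V. Tassion, Counting minimal cutsets and $p_c<1$. {\em Forum Math. Pi} (2025).

\bibitem{HH} N. Halberstam and T. Hutchcroft, Uniqueness of the infinite tree in low-dimensional random forests. {\em Probab. Math. Phys.} 5 (2024).

\bibitem{HST} I. Hartarsky, F. Severo and A. Teixeira, Weighted isoperimetry implies percolation. arXiv:2609.07768.

\bibitem{LuP} T. \L uczak and B. Pittel, Components of random forests. {\em Combin. Probab. Comput.} 1 (1992).

\bibitem{LP} R. Lyons and Y. Peres, {\em Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem{OAI} OpenAI, No percolation at criticality on quasi-transitive graphs. Preprint (2026), github.com/openai/math.

\bibitem{PV} G. Paouris and P. Valettas, A Gaussian small deviation inequality for convex functions. {\em Ann. Probab.} 46 (2018).

\bibitem{Pre} A. Pr\'ekopa, On logarithmic concave measures and functions. {\em Acta Sci. Math. (Szeged)} 34 (1973).

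\bibitem{RY} A. Raoufi and A. Yadin, Indicable groups and $p_c<1$. arXiv:1606.06139.

\bibitem{RX} G. Ray and B. Xiao, Forests on wired regular trees. {\em ALEA Lat. Am. J. Probab. Math. Stat.} 19 (2022).

\bibitem{STZ} C. Sabot, P. Tarr\`es and X. Zeng, The vertex reinforced jump process and a random Schr\"odinger operator on finite graphs. {\em Ann. Probab.} 45 (2017).

\bibitem{SZ} T. Spencer and M. R. Zirnbauer, Spontaneous symmetry breaking of a hyperbolic sigma model in three dimensions. {\em Comm. Math. Phys.} 252 (2004).

\bibitem{TT} R. Tessera and M. Tointon, Sharp relations between volume growth, isoperimetry and escape probability in vertex-transitive graphs. arXiv:2001.01467.

\bibitem{Woess} W. Woess, {\em Random Walks on Infinite Graphs and Groups}. Cambridge University Press, 2000.

\end{thebibliography}

\end{document}
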